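\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathbb D}
\newcommand\T{\mathbb T}
\newcommand\CP{\mathbb{CP}}
\newcommand\G{\mathcal G}
\newcommand\Ocal{\mathcal O}
\newcommand\Ccal{\mathcal C}
\newcommand\qgot{\mathfrak q}
\newcommand\eps{\varepsilon}

\title[Gauss maps of complete minimal surfaces]{Which meromorphic functions are Gauss maps of complete minimal surfaces?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 30F99, 30H20}
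\keywords{Riemann surface, complete minimal surface, Gauss map, Bergman space}

\begin{document}

\begin{abstract}
We determine which holomorphic maps on an open Riemann surface of finite topology are Gauss maps of complete conformal minimal immersions into $\R^n$, $n\ge3$. Every meromorphic function on the plane is such a Gauss map. A meromorphic function on the disc is one if and only if it is not a quotient of two square integrable holomorphic functions. On an arbitrary open Riemann surface we give a sufficient condition, which holds for a generic map and allows the flux to be prescribed.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected open Riemann surface and $n\ge3$. A \emph{lift} of a holomorphic map $\G\colon M\to\CP^{n-1}$ is a nowhere vanishing holomorphic $1$-form $\Phi=(\phi_1,\dots,\phi_n)$ with $[\Phi]=\G$. Lifts exist \cite[Lemma 5.1]{AFL}, and any two differ by a zero-free holomorphic factor, or \emph{multiplier}. A lift is \emph{complete} if $\int_\gamma|\Phi|=\infty$ for every divergent path $\gamma$.

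Suppose that $\G$ takes values in the quadric $Q_{n-2}=\{z_1^2+\dots+z_n^2=0\}$. The conformal minimal immersions $M\to\R^n$ with generalized Gauss map $\G$ are the maps $X=2\int\Re\Phi$, where $\Phi$ is a lift with exact real part \cite{Oss}. The flux of $X$ is given by the periods of $\Im\Phi$, and $X$ is complete precisely when $\Phi$ is. For $n=3$ we identify $\G$ with the meromorphic function $g=\phi_3/(\phi_1-i\phi_2)$.

Alarc\'on, Forstneri\v c and L\'opez \cite[Theorem 1.1]{AFL} proved that every holomorphic map $\G\colon M\to Q_{n-2}$ is the Gauss map of a conformal minimal immersion. If $\G$ is \emph{full}, that is, its image lies in no hyperplane, then the flux can be prescribed and the immersion can be made injective for $n\ge5$. In this paper we ask when the immersion can be made complete. In the simply connected case the answer is as follows. Here $A^2$ is the Bergman space of square integrable holomorphic functions on the unit disc $\D$.

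\begin{theorem}\label{th:simply}
\textup{(a)} Every meromorphic function on $\C$ is the Gauss map of a complete conformal minimal immersion $\C\to\R^3$.

\textup{(b)} A meromorphic function on $\D$ is the Gauss map of a complete conformal minimal immersion $\D\to\R^3$ if and only if it is not a quotient of two functions in $A^2$.
\end{theorem}

Recognizing the Gauss maps of complete minimal surfaces is an old problem; see the accounts in \cite{ALa,ALo}. Necessary conditions are due to Osserman \cite{Oss}, Xavier \cite{Xav}, Weitsman and Xavier \cite{WX}, and Fujimoto \cite{Fuj}, who showed that a nonconstant such map omits at most four values. Su and Li gave a sufficient condition of Nevanlinna type on the plane and the disc (see \cite[Section 1]{ALa} for references). Alarc\'on and L\'arusson \cite{ALa} determined the homotopy type of the space of these maps.

To treat other surfaces we need some terminology. A \emph{puncture} of $M$ is an end with a neighborhood $\{|z|\ge r_0\}$, and a \emph{boundary end} is an end with a neighborhood $\{r_0\le|z|<1\}$. If $M$ has finite topology, every end is of one of these two kinds.

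\begin{definition}\label{def:wild}
Let $\G\colon M\to\CP^{n-1}$ be holomorphic.

(a) $\G$ is \emph{integrable} on an open set $U$ if $\G|_U=[F]$ for a nowhere vanishing holomorphic quadratic differential $F\,dz^2$ with values in $\C^n$ and $\int_U|F|\,dA<\infty$.

(b) An end is \emph{wild} if each of its neighborhoods contains a simply connected domain, with piecewise smooth boundary in $M$, on which $\G$ is not integrable.

(c) Let $f\,dz$ be a lift near a puncture $z=\infty$. The measure $\mu=\frac1{2\pi}\Delta\log|f|$ depends only on $\G$. The puncture is \emph{tame} if $\int_{|z|>r_0}|z|^{-1/2}d\mu<\infty$. The lift has \emph{slow growth} if
\[
 \int_{r_0}^\infty \Big(\max_{r_0\le|z|\le r}\log^+|f|\Big)\,r^{-3/2}\,dr<\infty,
\]
and it is \emph{singular} if $f\,dz$ does not extend holomorphically to the puncture.
\end{definition}

In terms of the Nevanlinna characteristic, tameness means $\int^\infty T(r)r^{-3/2}dr<\infty$. Our existence theorem puts no restriction on the topology of $M$.

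\begin{theorem}\label{th:general}
Let $\G\colon M\to Q_{n-2}$ be holomorphic. Assume that every end of $M$ is wild or a tame puncture, and that at least one end is wild. Then $\G$ is the Gauss map of a complete conformal minimal immersion $X\colon M\to\R^n$ with vanishing flux. If $\G$ is full, then $X$ can be chosen with any given flux, and injective if $n\ge5$.

If all ends are wild, then every conformal minimal immersion with Gauss map $\G$ is a locally uniform limit of complete ones with the same Gauss map and flux.
\end{theorem}

For finite topology this leads to a characterization.

\begin{theorem}\label{th:finite}
Let $M$ have finite topology and let $\G\colon M\to Q_{n-2}$ be holomorphic.
\begin{enumerate}
\item[(i)] If $\G$ is integrable on a neighborhood of some boundary end, then it is not the Gauss map of a complete conformal minimal immersion.
\item[(ii)] If \textup{(i)} does not apply and some end is not a tame puncture, then Theorem \ref{th:general} applies. In particular, $\G$ is the Gauss map of a complete conformal minimal immersion.
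\item[(iii)] If all ends are tame punctures, then the complete lifts are those which are singular and of slow growth at every end. Up to constant factors there are at most countably many, and $\G$ is the Gauss map of a complete conformal minimal immersion if and only if one of these lifts has exact real part.
\end{enumerate}
\end{theorem}

Part (iii) extends the classical description of complete surfaces of finite total curvature by meromorphic data \cite{Hub,Oss}. There the period condition is a real obstruction, and the exponent $1/2$ is sharp (Example \ref{ex}). For infinite topology we prove only the sufficient condition of Theorem \ref{th:general}. It is enough to answer a question of Alarc\'on and L\'opez \cite[Section 1.2]{ALo}.

\begin{corollary}\label{cor:generic}
On every open Riemann surface $M$, the Gauss maps of complete conformal minimal immersions $M\to\R^n$ form a residual subset of $\Ocal(M,Q_{n-2})$ in the compact-open topology.
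\end{corollary}

Theorem \ref{th:simply}(b) also gives explicit criteria.

\begin{corollary}\label{cor:growth}
A nonconstant meromorphic function $g$ on $\D$ is the Gauss map of a complete conformal minimal immersion $\D\to\R^3$ if $\int_0^1e^{2T(r,g)}dr=\infty$, or if its zeros in some Stolz angle violate the Blaschke condition.
\end{corollary}

The main technical result concerns lifts and does not involve the quadric.

\begin{theorem}\label{th:main}
Let $\G\colon M\to\CP^{n-1}$ be holomorphic, and let $\Lambda\subset\C^n$ be the linear span of the lines $\G(x)$, $x\in M$. Assume that every end is wild or a tame puncture, and that at least one end is wild. Then every homomorphism $\qgot\colon H_1(M;\Z)\to\Lambda$ is the period map of a complete lift of $\G$. If all ends are wild, the complete lifts are dense among the lifts with periods $\qgot$.
\end{theorem}

As in the construction of Jorge and Xavier \cite{JX}, we surround a compact set by a wall that is expensive to cross. Since the Gauss map is fixed, the openings of the wall cannot be hidden in a labyrinth. We close them one at a time by attaching a disc that reaches far into a wild end. The multiplier on that disc comes from Brouwer's fixed point theorem and an averaged form of the Gehring--Hayman inequality \cite{GH}, valid without univalence. Attaching discs through narrow necks is reminiscent of the exposing of boundary points in \cite{FW}. Periods are controlled by the method of period dominating multipliers from \cite{AFL}.

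\subsection*{Organization of the paper}
Sections \ref{sec:area} and \ref{sec:discs} construct the multipliers on discs. Section \ref{sec:ends} studies boundary ends and punctures. Theorem \ref{th:main} is proved in Section \ref{sec:proof}, and the remaining results in Section \ref{sec:appl}.

\subsection*{Notation}
We write $\T=b\D$, $\C_*=\C\setminus\{0\}$, $\C^n_*=\C^n\setminus\{0\}$ and $H_r=\{|z|<r,\ \Im z>0\}$. The zero-free holomorphic functions on a neighborhood of a set $K$ form the group $\Ocal^*(K)$. A compact set is \emph{Runge} if its complement has no relatively compact component. Paths are locally rectifiable. The letters $C,c$ denote positive constants that may change from line to line.

\section{An averaged Gehring--Hayman inequality}\label{sec:area}

\begin{proposition}\label{pr:GH}
Let $F\colon\D\to\C^n$ be holomorphic, with $|F|$ continuous on $\overline\D$. Let $d$ be the path distance on $\overline\D$ defined by $|F|\,|dz|$. Then, with an absolute constant $C$,
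\[
 \int_\D|F|\,dA\le C\int_\T d(-\zeta,\zeta)\,|d\zeta|.
\]
\end{proposition}

\begin{proof}
Let $S=\{w=x+iy:|y|<\pi/2\}$ and $Q=\{|x|,|y|<1/4\}$. We claim that for every $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{eq:cross}
 \int_Q|\phi|\,dA\le C_\eta\int_\gamma|\phi|\,|dw|+\eta I,\qquad
 I=\int_{S\cap\{|x|<6\}}|\phi|\cos y\,dA,
\end{equation}
for every holomorphic $\phi\colon S\to\C^n$ and every path $\gamma$ in $S\cap\{|x|\le5\}$ from $\{x=-5\}$ to $\{x=5\}$.

Complete $\gamma$ to closed curves $\Gamma_\pm$ by two vertical segments and the horizontal segment at height $\pm1$. The cycle $\Gamma_+-\Gamma_-$ bounds the rectangle $[-5,5]\times[-1,1]$. Hence, for each $w_0\in Q\setminus\gamma$, one of the two curves has nonzero winding number about $w_0$. On that curve apply Cauchy's formula to $\phi k_\pm$, where
\[
 k_\pm(w)=\cosh^3(w-5)\cosh^3(w+5)\,e^{-m(w\mp2i)^2},\qquad m>0.
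\]
We have $|k_\pm|\ge ce^{3m}$ on $Q$, and $|k_\pm|\le Ce^m\cos^3y$ on the three added segments. The mean value inequality gives $|\phi|\le CI/\cos^3y$ for $|x|\le5$. Therefore
\[
 |\phi(w_0)|\le C_m\int_\gamma\frac{|\phi(w)|}{|w-w_0|}\,|dw|+Ce^{-2m}I.
\]
Integrating over $w_0\in Q$ and taking $m$ large proves \eqref{eq:cross}.

For $\zeta\in\T$, map $\D$ onto $S$ by $w=\log\frac{\zeta+z}{\zeta-z}$ and write $F\,dz=\phi\,dw$. Take a path from $-\zeta$ to $\zeta$ of almost minimal length. By continuity of $|F|$ we may assume that it lies in $\D$ apart from its endpoints, so it crosses every vertical slab of $S$. Apply \eqref{eq:cross} to all horizontal translates and integrate over the translation parameter. Since $|\phi|\,dA(w)=|F|\,|w'|\,dA(z)$, we obtain
\[
 \frac12\int_{\{|y|<1/4\}}|F|\,|w'|\,dA\le10\,C_\eta\, d(-\zeta,\zeta)+12\,\eta\int_\D|F|\,|w'|\cos y\,dA.
\]
Here $|w'|=2/|\zeta^2-z^2|$ and $\cos y=(1-|z|^2)/|\zeta^2-z^2|$. For fixed $z$ it follows that $\int_\T|w'|\cos y\,|d\zeta|\le4\pi$. Moreover, $|y|<1/4$ and $|w'|\ge c/(1-|z|)$ for all $\zeta$ in an arc of length $c(1-|z|)$. Integration over $\zeta$ thus gives
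\[
 c\int_\D|F|\,dA\le10\,C_\eta\int_\T d(-\zeta,\zeta)\,|d\zeta|+48\pi\eta\int_\D|F|\,dA.
\]
The last integral is finite, and it is absorbed when $\eta$ is small.
\end{proof}

\section{Multipliers on discs}\label{sec:discs}

The next lemma moves a boundary arc to distance one from a given point. Its cost, measured by the integral in (c), does not depend on the map.

\begin{lemma}\label{lem:brouwer}
Let $f\colon\overline\D\to\C^n_*$ be continuous and holomorphic in $\D$. Let $I,J\subset\T$ be disjoint closed arcs, let $p\in J$, and let $W_0\colon\T\to(0,C_0]$ be continuous. There is a continuous function $u$ on $\overline\D$, harmonic in $\D$, such that $\lambda=e^u|f|$ has the following properties.
\begin{enumerate}
\item[(a)] $\lambda\ge W_0$ on $\T$, with equality on $J$.
\item[(b)] The distance from $p$ to $I$ in the metric $\lambda|dz|$ is at least $1$.
\item[(c)] $\int_\D\lambda\,dA\le C(1+C_0)$, where $C$ is an absolute constant.
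\end{enumerate}
\end{lemma}

\begin{proof}
Choose a continuous $\chi\colon\T\to[0,1]$ that vanishes on $J$ and equals $1$ near $I$. Divide $\T$ into $m$ equal closed arcs. Let $I_1,\dots,I_l$ be those meeting $I$, with midpoints $\zeta_j$, and put
\[
 B_j(z)=m\,|1+m(1-\bar\zeta_jz)|^{-3}.
\]
The function $\log B_j$ is harmonic on $\overline\D$. Set $A=500$. For $t\in[0,A]^l$ let $\lambda_t=e^{u_t}|f|$, where $u_t$ is the harmonic function for which
\[
 \lambda_t=W_t:=W_0+\chi\sum_jt_jB_j\quad\text{on }\T.
\]
Then (a) holds. The $\lambda_t$-distance $d_j(t)$ from $p$ to $I_j$ is continuous in $t$.

With $\mathcal P$ the Poisson integral, we have $\log\lambda_t=\mathcal P[\log W_t]-\kappa$, where $\kappa=\mathcal P[\log|f|]-\log|f|$ is continuous and vanishes on $\T$. Take $m$ so large that $\kappa\le\log2$ for $|z|\ge1-1/m$, that $AB_j\le W_0$ wherever $\chi<1$, and that $p$ is farther than $1/m$ from every $I_j$. If $t_j=A$, then $W_t\ge AB_j$ on $\T$, so $\lambda_t\ge AB_je^{-\kappa}$ on $\overline\D$. Within Euclidean distance $1/m$ of $I_j$ this gives $\lambda_t\ge Am/(2\cdot6^3)$. Hence $t_j=A$ implies $d_j(t)>1$.

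By Brouwer's theorem, the self-map of $[0,A]^l$ with components
\[
 \max\{0,\min\{A,\ t_j+1-d_j(t)\}\}
\]
has a fixed point $t$. There $t_j<A$ and $d_j(t)\ge1$ for all $j$, and $d_j(t)=1$ whenever $t_j>0$. Thus $\lambda=\lambda_t$ satisfies (b).

It remains to bound the diameter of $\T$. If $t=0$, it is at most $\pi C_0$. Otherwise let $\sigma(\zeta)$ be the arc distance from $\zeta\in\T$ to the nearest $\zeta_j$ with $t_j>0$. Summing the bounds $B_j(\zeta)\le Cm(1+m|\zeta-\zeta_j|)^{-3}$ gives
\[
 W_t(\zeta)\le C_0+Cm\,(1+m\sigma(\zeta))^{-2}.
\]
So the arc from $\zeta$ to this nearest $\zeta_j$, and also the arc $I_j$, have $\lambda$-length at most $C(1+C_0)$. Since $d_j(t)=1$, every point of $\T$ lies within distance $C(1+C_0)$ of $p$. Proposition \ref{pr:GH}, applied to $e^{u+iu^*}f$ with $u^*$ a harmonic conjugate of $u$, gives (c).
\end{proof}

If $[f]$ is not integrable, the uniform bound (c) forces these multipliers to tend to zero as the disc grows. We need the following precise form of this fact.

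\begin{lemma}\label{lem:cap}
Let $f$ be a holomorphic map from a neighborhood of $H_1\cup(-1,1)$ to $\C^n_*$ such that $[f]$ is not integrable on $H_1$. For $r<1$ close to $1$ there are numbers $T_r$, with $T_r\to+\infty$ as $r\to1$, and holomorphic functions $\beta_r$ on $H_r\cup\{|z|<1/16\}$ with the following properties, the constants being independent of $r$.
\begin{enumerate}
\item[(a)] $\beta_r$ is real on $(-1/16,1/16)$, $\beta_r(0)=0$, $\beta_r'(0)=1$, and $|\beta_r|\le C$ for $|z|\le1/20$.
\item[(b)] Let $a>0$ be small and then $r$ close to $1$. Every divergent path in $H_r$ that starts on $\{|z|=a\}$ and does not converge to a point of $[-2a,2a]$ has length at least $c/T_r$ in the metric $|e^{iT_r\beta_r}f|\,|dz|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a conformal map $\psi\colon\D\to H_1$ and put $\psi_r=r\psi$ for $9/10\le r<1$. Choose $C_0$ larger than $|f\circ\psi_r|\,|\psi_r'|$ on $\psi_r^{-1}([-1/2,1/2])$ for all these $r$. Apply Lemma \ref{lem:brouwer} to $f\circ\psi_r$ with
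\[
 W_0=\min\{C_0,\,|f\circ\psi_r|\,|\psi_r'|\},
\]
where $p$, $J$, $I$ are the preimages of $0$, $[-1/8,1/8]$ and $bH_r\setminus(-1/4,1/4)$. The function $W_0$ is continuous and positive, since $|\psi_r'|\to\infty$ at the preimages of the two corners.

Transported to $H_r$, the resulting metric is $e^{v_r}|f|\,|dz|$, with $v_r$ harmonic on $H_r$ and continuous up to $(-r,r)$. We have $v_r\ge0$ on $[-1/2,1/2]$, $v_r=0$ on $[-1/8,1/8]$, and
\begin{equation}\label{eq:L1}
 \int_{H_r}e^{v_r}|f|\,|(\psi_r^{-1})'|\,dA\le C.
\end{equation}
By the mean value inequality, the $v_r$ are locally uniformly bounded above in $H_1$, and
\begin{equation}\label{eq:upper}
 v_r\le C\log(1/y)\quad\text{on }H_{2/3},\qquad y=\Im z.
\end{equation}

The numbers $S_r=-v_r(i/16)$ tend to $+\infty$. Otherwise, by Harnack's theorem, a sequence of the $v_r$ would converge to a harmonic function $v$ on $H_1$. By \eqref{eq:L1} and Fatou's lemma, $e^{v+iv^*}(\psi^{-1})'f$ would then be integrable, contrary to the hypothesis.

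For $z\in H_{3\rho/4}$ and $\zeta$ on the semicircle $|\zeta|=\rho$, the Poisson kernel of $H_\rho$ is comparable to $\Im z\,\Im\zeta$. Take $\rho=1/8$. By \eqref{eq:upper}, the positive part of $v_r$ contributes at most $Cy$ to the Poisson integral. Hence, for $r$ near $1$,
\[
 -CS_r\,y\le v_r\le-cS_r\,y\quad\text{on }H_{3/32}.
\]
So $v_r$ extends by odd reflection, and $T_r=-\partial_yv_r(0)$ is comparable to $S_r$. Defining $\beta_r$ by $\Re(iT_r\beta_r)=v_r$ and $\beta_r(0)=0$, we get (a).

Next let $|\zeta|=1/2$ and $\eta=\Im\zeta>0$. The harmonic function $C\log(100/\eta)-v_r$ is positive on $H_{2/3}\cap\{y>\eta/100\}$. Harnack's inequality gives $v_r(\zeta)\ge-C(T_r+\log(1/\eta))/\eta$. Since $v_r\ge0$ on $[-1/2,1/2]$, the Poisson formula with $\rho=1/2$ yields
\begin{equation}\label{eq:lower}
 v_r\ge-CT_r\,y\quad\text{on }H_{1/3}.
\end{equation}

Consider a path as in (b) of finite length. It converges to a point $x\in bH_r$, because the metric is bounded below in the coordinate $\psi_r^{-1}$. Since $v_r\le0$ on $H_{3/32}$, its initial point is within distance $1/2$ of $0$ when $a$ is small. If $x\notin(-1/4,1/4)$, its length is therefore at least $1/2$ by Lemma \ref{lem:brouwer}(b). If $x$ is real and $2a<|x|<1/4$, the path crosses the half-disc of radius $1/T_r$ about $x$, on which $e^{v_r}\ge c$ by \eqref{eq:lower}. This proves (b).
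\end{proof}

\section{Boundary ends and punctures}\label{sec:ends}

The obstruction at a boundary end follows from a cutoff argument in the manner of Gaffney \cite{Gaf}. It is related to Xavier's use of an integral Liouville theorem in \cite{Xav}.

\begin{lemma}\label{lem:necessary}
Let $f\,dz$ be a lift on $A=\{r_0<|z|<1\}$ for which every path tending to $\T$ has infinite length. If $h\in\Ocal(A)$ and $\int_A|hf|\,dA<\infty$, then $h=0$.
\end{lemma}

\begin{proof}
Fix $r_1\in(r_0,1)$, and let $d$ be the distance from the circle $|z|=r_1$ in $\{r_1\le|z|<1\}$. The function $\chi_s=\max\{0,1-d/s\}$ has compact support, equals $1$ on this circle, and satisfies $|\nabla\chi_s|\le|f|/s$. By Stokes' theorem, for every $j\in\Z$,
\[
 \Big|\int_{|z|=r_1}z^jh\,dz\Big|\le\frac{C_j}{s}\int_A|hf|\,dA\longrightarrow0\qquad(s\to\infty).
\]
So all Laurent coefficients of $h$ vanish.
\end{proof}

\begin{lemma}\label{lem:boundary}
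If a boundary end is not wild, then $\G$ is integrable on one of its neighborhoods.
\end{lemma}

\begin{proof}
For some $r<1$, the map $\G$ is integrable on $S_1=\{r<|z|<1,\ |\arg z|<2\}$ and on $S_2=-S_1$. Let $f\,dz$ be a lift, and choose $h_j\in\Ocal^*(S_j)$ with $h_jf$ integrable. Put $y=1-|z|$.

On a slightly smaller sector, the subharmonic function $w_j=\log|h_jf|$ is at most $C\log(1/y)$. Truncate this sector at the radius $1-y$, and bound the value of $w_j$ at a fixed point by its integral against harmonic measure. This shows that the integral of $|w_j|$ over the arc of radius $1-y$ in a still smaller sector is $O(\log(1/y))$.

Let $k=\log(h_1/h_2)$ on the two components of $S_1\cap S_2$. Since $\Re k=w_1-w_2$, the function $|\Re k|\,y^{-3/4}$ is integrable near $\pm i$. By Fubini's theorem there are $\zeta_\pm\in\T$ near $\pm i$ such that $|\Re k|\,y^{-7/4}$ is integrable on Stolz angles at $\zeta_\pm$. In narrower Stolz angles $\Gamma_\pm$, interior estimates give $|k'|\le Cy^{-5/4}$, and hence $|k|\le Cy^{-1/4}$.

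On a thin annulus $A=\{r_1<|z|<1\}$ take a smooth $\chi\colon A\to[0,1]$ with $|d\chi|\le C/y$, equal to $1$ on the right component of $A\setminus(\Gamma_+\cup\Gamma_-)$ and to $0$ on the left one. The Cauchy transform $s$ of $k\bar\partial\chi$ satisfies $|s|\le C\sum_\pm|z-\zeta_\pm|^{-1/4}$. The expressions $h_2e^{\chi k-s}$ and $h_1e^{(\chi-1)k-s}$ define one function $h\in\Ocal^*(A)$. Since $\Re(1-\bar\zeta_\pm z)^{-1/4}\ge c|z-\zeta_\pm|^{-1/4}$, the map
\[
 \exp\Big(-C'\sum_\pm(1-\bar\zeta_\pm z)^{-1/4}\Big)\,hf
\]
is integrable on $A$ when $C'$ is large.
\end{proof}

At a puncture we use two classical results.
\begin{itemize}
\item \emph{Beurling's estimate} \cite[Section 4.5]{Ran}. If the complement of an open set $\Omega\subset\C$ contains a path from $0$ to $\infty$, then the harmonic measure of $\{|\zeta|=s\}$ in $\Omega\cap\{|\zeta|<s\}$, evaluated at $z$, is at most $C(|z|/s)^{1/2}$.
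\item \emph{The theorem of Lewis, Rossi and Weitsman} \cite[Theorem 1]{LRW}. If $w$ is subharmonic on $\C$ and $\max_{|z|=s}w/\log s\to\infty$, then there is a path to $\infty$ along which $w\to+\infty$ and $\int e^{-w}|dz|<\infty$.
\end{itemize}
The exponent $1/2$ appears for the same reason as in Hayman's theorem on asymptotic values \cite{Hay}.

\begin{lemma}\label{lem:puncture}
\textup{(a)} A puncture that is not tame is wild.

\textup{(b)} Near a tame puncture there is a lift of slow growth. Any two such lifts differ by a factor that is meromorphic at the puncture.

\textup{(c)} A lift is complete at a tame puncture if and only if it is singular and has slow growth there.
\end{lemma}

\begin{proof}
(a) After a rotation, $\int|z|^{-1/2}d\mu$ diverges over the sector $|\arg z|\le\pi/4$. Use the coordinate $\omega=\sqrt z$ on the domain $U=\{\Re\sqrt z>s\}$, which lies in $\{|z|>s^2\}$. Suppose that $F\,d\omega^2$ is an integrable representative of $\G$ on $U$. Then $F$ is bounded on $\{\Re\omega>s+1\}$. The Riesz measure $\mu$ of $\log|F|$ therefore satisfies the Blaschke condition $\int(\Re\omega-s-1)^+|\omega|^{-2}d\mu<\infty$. This contradicts the divergence.

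(b) Assume $r_0\ge1$ and put
\[
 \varphi(z)=\int_{|a|>r_0}\log|1-z/a|\,d\mu(a),\qquad
 \nu(r)=\int_{|a|>r_0}\log(1+r/|a|)\,d\mu(a).
\]
Then $\varphi(z)\le\nu(|z|)$, and tameness gives $\int_1^\infty\nu(r)r^{-3/2}dr<\infty$. In particular $\nu(r)=o(r^{1/2})$. For every lift $f\,dz$ we have
\begin{equation}\label{eq:repr}
 \log|f|=\varphi+\alpha\log|z|+u+O(1)\qquad(z\to\infty),
\end{equation}
with $\alpha\in\R$ and $u$ harmonic on $\C$. Thus $e^{-u-iu^*}f\,dz$ has slow growth.

The circular means of $\varphi$ are nonnegative, so those of $|\varphi|$ are $o(r^{1/2})$. If $f\,dz$ has slow growth, the means of $u^+$ are then $o(r^{1/2})$, and $u$ is constant. Hence the quotient of two lifts of slow growth has polynomial growth.

(c) Suppose first that $u$ is constant. If $\mu$ has finite mass, then $f$ has polynomial growth, and $f\,dz$ is complete exactly when it has a pole. If $\mu$ has infinite mass, then $f\,dz$ is singular. Choose $r_1$ with $\mu(\{r_0<|a|\le r_1\})+\alpha\ge0$. For large $|z|$,
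\[
 \log|f(z)|\ge\ell(|z|)-C,\qquad \ell(r)=\int_{|a|>r_1}\log\big|1-r/|a|\big|\,d\mu(a).
\]
The integral $\int_0^\infty\log|1-r|\,r^{-3/2}dr$ vanishes, and its integrand is negative for $r<2$ and positive for $r>2$. Hence $\int_s^\infty\ell(r)r^{-3/2}dr\ge0$ for all $s>0$. Jensen's inequality gives $\int_s^\infty e^{\ell}r^{-3/2}dr\ge2s^{-1/2}$, so $\int_s^\infty e^\ell dr\ge2s$ for all $s$. This integral must therefore diverge, and $f\,dz$ is complete.

Suppose now that $u$ is nonconstant, normalized by $u(0)=0$. We find a path to $\infty$ of finite length. Let $\Omega$ be a component of $\{u<0\}$. Its complement contains a level curve of $u$ from $0$ to $\infty$. By Beurling's estimate, a nonnegative subharmonic function on $\C$ that vanishes off $\Omega$ either is zero or has maximum at least $cs^{1/2}$ on all large circles $|z|=s$.

Put $\nu_1(r)=\nu(r)+|\alpha|\log(1+r)$. The function $\nu_1(|z|)$ is subharmonic. The solutions of the Dirichlet problems on $\Omega\cap\{|z|<s\}$ with these boundary values increase with $s$. By Beurling's estimate their limit $V$ satisfies
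\[
 \nu_1(|z|)\le V(z)\le\nu_1(|z|)+C|z|^{1/2}\int_{|z|}^\infty s^{-1/2}d\nu_1(s)=o(|z|^{1/2}).
\]
By the preceding paragraph, $-u-V$ is positive somewhere in $\Omega$. Its positive part $w$, extended by zero, is subharmonic on $\C$, and its maximum on $|z|=s$ is at least $cs^{1/2}$ for large $s$. Far out on the path given by \cite{LRW} we have $w>0$, so \eqref{eq:repr} gives $|f|\le Ce^{u+V}=Ce^{-w}$. This path has finite length.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Let $P$ be the set of ends that are not wild. They are tame punctures, and filling them in gives an open Riemann surface $N=M\cup P$. Every non-relatively compact component of the complement of a compact subset of $N$ contains a neighborhood of a wild end.

Near each $p\in P$ take a lift of slow growth. After multiplying it by a high negative power of a local coordinate centered at $p$, we may assume the following.
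\begin{enumerate}
\item[$(*)$] For every nonzero linear form $\ell$ on $\Lambda$, the composition of $\ell$ with the lift has an essential singularity or a pole of order at least two at $p$.
\end{enumerate}
Holomorphic line bundles on $N$ are trivial. So there is a lift $\Phi$ on $M$ that differs from each of these local lifts by a factor holomorphic and nonzero at $p$. By Lemma \ref{lem:puncture}, $h\Phi$ is complete at every point of $P$ for all $h\in\Ocal^*(N)$.

In this section a \emph{compact domain} is a connected, smoothly bounded, compact Runge subset of $N$ whose boundary misses $P$. Periods on a set $S$ mean periods on $S\setminus P$. The first two lemmas adapt \cite[Sections 2--4]{AFL} to the presence of $P$. We use the Mergelyan theorem on Riemann surfaces, also for maps into $\C_*$; see \cite[Chapter 1]{AFLbook}.

\begin{lemma}\label{lem:spray}
Let $S\subset N$ be a connected Runge set consisting of finitely many smoothly bounded compact pieces joined by disjoint arcs, with $S\cap P\subset\mathring S$. Let $h\colon S\to\C_*$ be continuous and holomorphic in $\mathring S$. There are $b_1,\dots,b_l\in\Ocal(N)$ such that the map sending $\zeta\in\C^l$ to the periods of $e^{\sum\zeta_jb_j}h\Phi$ on $S$ is a submersion to $\mathrm{Hom}(H_1(S\setminus P;\Z),\Lambda)$ at $\zeta=0$.
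\end{lemma}

\begin{proof}
Take a homology basis consisting of the boundaries of small discs about the points of $S\cap P$, and of loops that avoid these discs. We may arrange that each loop has a subarc disjoint from the other loops, and that the union of the loops and discs is Runge. Denote the basis by $\{\gamma_j\}$.

If the assertion fails, there are linear forms $\ell_j$ on $\Lambda$, not all zero, with $\sum_j\int_{\gamma_j}bh\,\ell_j(\Phi)=0$ for all $b\in\Ocal(N)$. By Mergelyan's theorem this holds for all $b$ continuous on the loops and holomorphic on the discs. So each $\ell_j(\Phi)$ either vanishes along an arc or is holomorphic at a point of $P$. By the identity principle and $(*)$, all $\ell_j$ vanish, a contradiction.
\end{proof}

By the implicit function theorem, if $h_k\to h$ uniformly on $S$, then factors $e^{\sum\zeta_jb_j}$ with $\zeta\to0$ give $h_k\Phi$ the periods of $h\Phi$. We call this \emph{correcting the periods}. The proof also works when the $b_j$ are taken on another open Riemann surface that contains a neighborhood of $S$ and in which $S$ is Runge.

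\begin{lemma}\label{lem:extend}
Let $K\subset\mathring L$ be compact domains, and let $h\in\Ocal^*(K)$ be such that $h\Phi$ has periods $\qgot$ on $K$. Then $h$ is a uniform limit on $K$ of functions $\tilde h\in\Ocal^*(L)$ such that $\tilde h\Phi$ has periods $\qgot$ on $L$.
\end{lemma}

\begin{proof}
Form $S\subset L$ by adding to $K$ small discs about the points of $P\cap L\setminus K$, an arc joining each disc to $K$, and further arcs with both ends on $bK$, so that $L\setminus P$ deformation retracts onto $S\setminus P$. We extend $h$ to $S$ with periods $\qgot$.

By $(*)$, near each new point $p\in P$ there is a holomorphic function with value $1$ at $p$ whose product with $\Phi$ has the required residue. Take the disc so small that this function has no zeros. Extend $h$ continuously and without zeros over the arcs.

On an arc with both ends on $bK$, the values of $\Phi$ along any subarc span $\Lambda$. We can therefore change $h$ on the first half of the arc to obtain the required integral. A small perturbation removes any zeros, and a small change on the second half restores the integral. Finally, approximate $h$ on $S$ by functions in $\Ocal^*(N)$ and correct the periods.
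\end{proof}

The next lemma is the inductive step that produces completeness.

\begin{lemma}\label{lem:wall}
Let $K$ be a compact domain and $h\in\Ocal^*(K)$. There are a compact domain $L$, obtained by adding to $K$ a collar disjoint from $P$, and a function $\tilde h\in\Ocal^*(L)$ arbitrarily close to $h$ on $K$, such that $\tilde h\Phi$ and $h\Phi$ have the same periods and the $|\tilde h\Phi|$-distance from $K$ to $bL$ is at least $1/2$.
\end{lemma}

\begin{proof}
\emph{Step 1: a wall with finitely many gates.}
Add a thin collar to $K$, disjoint from $P$, to obtain a compact domain $D$ with real analytic boundary such that $h\in\Ocal^*(D)$. By a theorem of Ahlfors \cite{Ahl} there is a nonconstant $q\in\Ocal(D)$ with $|q|=1$ on $bD$. Then $|q|<1$ in $\mathring D$ and $dq\ne0$ on $bD$. For large $m\in\mathbb N$ put
\[
 \omega=\frac{1+q^m}{1-q^m},\qquad \Psi=\frac{e^{m(1-\omega)}}{(1-q^m)^2}\,h\Phi,\qquad E=\{x\in bD:q(x)^m=1\}.
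\]
Since $q^m\to0$ exponentially on $K$, we have $\Psi/\Phi\to h$ there. Correct the periods of $\Psi$ by a factor that tends to $1$ uniformly on $D$. We have
\[
 d(e^{-m\omega})=-2m^2q^{m-1}e^{-m\omega}(1-q^m)^{-2}dq,
\]
and $|dq|\le C|h\Phi|$ on the collar. So we can fix $m>2$ such that $\Psi/\Phi$ is as close to $h$ on $K$ as we wish, $|\omega-1|<1/2$ on $K$, and
\begin{equation}\label{eq:wall}
 |\Psi|\ge200\,|d(e^{-m\omega})|\quad\text{on }D\setminus(K\cup E).
\end{equation}

For $x\in bD\setminus E$ let $Z_x$ be the component containing $x$ of the set $\{|\omega-\omega(x)|\le1/m\}\subset D\setminus E$. Since $\Re\omega(x)=0$, the set $Z_x$ misses $K$, and $|\Psi|\ge200\,me^{-1}|d\omega|$ on it. Thus
\begin{equation}\label{eq:Zx}
 \text{every path in $D$ from $x$ that leaves $Z_x$ has length at least $200/e$.}
\end{equation}
Call $p\in E$ a \emph{gate} of a form if, near $p$, the form equals $g\,d(e^{-m\omega})$ with $g$ holomorphic and $|g(p)|>100$. By \eqref{eq:wall}, all points of $E$ are gates of $\Psi$. Fix small pairwise disjoint neighborhoods $V_p$ of these points, disjoint from $K$.

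\smallskip
\emph{Step 2: attaching a disc at a gate.}
We treat the gates in turn, starting with $\Omega=\mathring D$. At each stage $\Omega$ is an open set that retracts onto $K$. Its closure is a compact Runge set, obtained from $D$ by attaching closed discs along boundary arcs near the gates already treated. We have a form $\Psi$ with $\Psi/\Phi\in\Ocal^*(\Omega)$, and the remaining points of $E$ are gates of $\Psi$. Let $p$ be one of them.

The component of $N\setminus\overline\Omega$ adjacent to $p$ contains the closure of a domain $U_0\subset M$ as in Definition \ref{def:wild}(b). Join $U_0$ to a short arc of $bD\cap V_p$ around $p$ by a band in $M$ that is otherwise disjoint from $\overline U_0\cup\overline\Omega$. The union is a simply connected domain $U$ on which $\G$ is not integrable.

Choose a conformal map $z\colon U\to H_1$ that takes a smaller boundary arc around $p$ onto $(-1,1)$, with $z(p)=0$. By reflection, $z$ is also a coordinate near $p$, in which $D=\{\Im z\le0\}$. We identify points with their coordinates and write $\Phi=f\,dz$. For some $t>0$, the function $-m\omega-it/z$ is holomorphic near $0$ and imaginary on the real axis. Hence
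\[
 \Psi=e^kf\,d(e^{it/z})\quad\text{near }p,
\]
where $k$ is holomorphic and $|e^kf|>100$ near $0$.

Apply Lemma \ref{lem:cap} to $f$, write $T=T_r$ and $\beta=\beta_r$, and put $\eps=\sqrt{t/T}$. All limits below are taken as $r\to1$. The new open set is
\[
 \Omega'=\Omega\cup(-2\eps,2\eps)\cup H_r.
\]
Near the opening, and on $H_r$, we use the coordinate $w$ given by
\[
 z=w+\eps^2/w,\qquad\Im w>0.
\]
This maps the upper half-plane onto the plane slit along $\{z\in\R:|z|\ge2\eps\}$. The side $\Im z>0$ corresponds to $|w|>\eps$, and there $w=z+O(\eps^2)$ away from $z=0$. The side $\Im z<0$ corresponds to $|w|<\eps$, and there $Tw\to t/z$ away from $z=0$. Both statements hold with derivatives.

The function $\beta(w+\eps^2/w)$ is holomorphic for $40\eps^2\le|w|\le1/40$ and invariant under $w\mapsto\eps^2/w$. Its Laurent expansion has the form
\[
 \beta(w+\eps^2/w)=\gamma_0+B(w)+B(\eps^2/w),
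\]
where $B$ is holomorphic for $|w|\le1/40$, has real coefficients, and $B(0)=0$. On $|w|=1/40$ the left side is $\beta(w)+O(\eps^2)$. Hence $\gamma_0=O(\eps^2)$ and $B'(w)=1+O(|w|+\eps^2)$ for $|w|\le1/100$.

Fix $a\in(0,t/10)$ so small that the following hold for $r$ near $1$. The disc $\{|z|\le6a\}$ lies in $V_p$. On it $k$ is holomorphic and $|e^kf|>100$, and at its points in $\Omega'$ we have $|w|\le1/100$ and $|B'(w)|\le2$. Finally, Lemma \ref{lem:cap}(b) applies.

On $\Sigma=\Omega'\cap(H_r\cup\{|z|<6a\})$ define a holomorphic function $\tilde\beta$ by
\[
 \tilde\beta=B(w)\ \text{ for }|z|<6a,\qquad
 \tilde\beta=\beta(z)-\gamma_0-B(\eps^2/w)\ \text{ on }H_r.
\]
The two formulas agree on the overlap. Let $k_r$ be Taylor polynomials of $k$ whose degrees tend to infinity so slowly that $|k_r|\le\frac14\log T$ for $|z|\le1$. Put
\[
 \Theta=iT\,(1-i\sqrt T\,w)\,e^{iT\tilde\beta+k_r}f\,dw\quad\text{on }\Sigma.
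\]
This is a lift of $\G$, because $|1-i\sqrt T\,w|\ge\max\{1,\sqrt T|w|\}$ for $\Im w>0$.

On the side $\Im z<0$, away from $0$, we have $TB(w)\to t/z$ and $\sqrt T\,w\to0$. Hence, for every $\delta>0$,
\begin{equation}\label{eq:match}
 \ell_r:=\log(\Theta/\Psi)\to0\quad\text{uniformly on }\{\delta\le|z|<6a,\ \Im z<0\}.
\end{equation}
On $H_r\cap\{|z|\ge a\}$ we have $T(\tilde\beta-\beta)=O(1)$, and so
\begin{equation}\label{eq:far}
 |\Theta|\ge c\,T^{5/4}\,|e^{iT\beta}f|\,|dz|\quad\text{on }H_r\cap\{|z|\ge a\}.
\end{equation}

We now glue $\Theta$ to $\Psi$. Let $\widehat\Omega$ be the union of $U$ and a thin open collar neighborhood of $\overline\Omega$. This surface does not depend on $r$, has finite topology, and retracts onto $K$. Each of its ends contains a free boundary arc, so none is a puncture. Hence $\widehat\Omega$ is biholomorphic to a relatively compact domain in an open Riemann surface $N'$ that retracts onto it.

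Let $\chi$ be a smooth function of $|z|$, equal to $1$ for $|z|\le4a$ and to $0$ for $|z|\ge5a$. Consider the form $\ell_r\bar\partial\chi$ on the side $\Im z<0$, extended by zero. It is supported in a fixed compact subset of $\widehat\Omega$ and tends to zero uniformly. A Cauchy kernel on $N'$ gives continuous functions $s_r$ with $\bar\partial s_r=\ell_r\bar\partial\chi$ and $s_r\to0$ uniformly on $\widehat\Omega$. Define
\[
 \Psi'=e^{-s_r}\Theta\ \text{ on }\Omega'\cap(H_r\cup\{|z|<4a\}),\qquad
 \Psi'=e^{\chi\ell_r-s_r}\Psi\ \text{ elsewhere in }\Omega'.
\]
Then $\Psi'/\Phi\in\Ocal^*(\Omega')$. Correct the periods of $\Psi'$ on $K$ with functions $b_j\in\Ocal(N')$. These are bounded on $\widehat\Omega$, so the correcting factor tends to $1$ uniformly there. By \eqref{eq:match} we obtain:
\begin{enumerate}
\item[(A)] $\Psi'/\Psi\to1$ uniformly on $\Omega\setminus\{|z|<\delta\}$ for every $\delta>0$. The two forms have the same periods, and for $r$ near $1$ the remaining gates are gates of $\Psi'$.
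\end{enumerate}

\smallskip
\emph{Step 3: the gate is closed.}
Put
\[
 \Ccal_p=\Omega'\cap(H_r\cup\{|z|<2a\}),\qquad \Ccal_p^+=\Omega'\cap(H_r\cup\{|z|<3a\}).
\]
We claim that for $r$ near $1$ the following holds.
\begin{enumerate}
\item[(B)] If a divergent path in $\Omega'$ starts outside $\Ccal_p^+$ and eventually stays in $\Ccal_p$, then its final part in $\Ccal_p^+$ has $|\Psi'|$-length at least $4$.
\end{enumerate}

Suppose first that the path accumulates at a real point $w_0$ with $|w_0+\eps^2/w_0|\le2a$. Then $|w_0|\ge\eps^2/(2a)\ge5/T$. On the half-disc $\{|w-w_0|\le1/T,\ \Im w>0\}$ we therefore have $\frac45|w_0|\le|w|\le\frac65|w_0|$, and hence $|z|\le\frac52a$. On this half-disc $|\Im B(w)|\le2/T$, so $|\Psi'|\ge50e^{-2}T|dw|$. The path crosses it, which costs at least $50e^{-2}>4$.

Otherwise the path eventually stays in $H_r\cap\{|z|>2a\}$ and does not converge to a point of $[-2a,2a]$. It entered $H_r$ through $(-2\eps,2\eps)$, so it has a final part in $H_r\cap\{|z|\ge a\}$ that starts on $\{|z|=a\}$. By \eqref{eq:far} and Lemma \ref{lem:cap}(b), this part has length at least $cT^{1/4}$, which tends to infinity. This proves (B).

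\smallskip
\emph{Step 4: conclusion.}
Write $z_p,a_p$ for the data at $p$. Since $\omega$ has a pole at $p$, there is $\delta_p>0$ such that $Z_x$ misses $\{|z_p|<\delta_p\}$ whenever $x\in bD\setminus E$ lies outside $\{|z_p|<2a_p\}$. At each gate choose $r$ so close to $1$ that $2\eps<\delta_p$ and (B) holds. By (A) we can also ensure that the accumulated change is as small as we wish on $K$, and is a factor between $1/2$ and $2$ on $\mathring D\setminus\bigcup_p\{|z_p|<\delta_p\}$ and on each previously constructed $\Ccal_p^+$. Let $\Omega$ and $\tilde h\Phi$ be the final set and form.

Consider a divergent path in $\Omega$ that starts in $K$. If it eventually stays in some $\Ccal_p$, its length is at least $2$ by (B). If not, it returns to $\mathring D\setminus\bigcup_p\{|z_p|<2a_p\}$ at arbitrarily late times. It then accumulates, from within $\mathring D$, at a point $x\in bD$ outside these discs. So it crosses $Z_x$, and its length is at least $100/e$ by \eqref{eq:Zx}.

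By the Hopf--Rinow argument, the points at distance at most $1/2$ from $K$ form a compact subset of $\Omega$. Choose $L\subset\Omega$ containing this set in its interior and obtained from $K$ by adding a collar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Start with a closed disc $L_0\subset M$ and $h_0=1$. Given $L_{j-1}$ and $h_{j-1}$, choose a compact domain $K_j$ containing $L_{j-1}$ in its interior, in such a way that the $K_j$ exhaust $N$. Lemmas \ref{lem:extend} and \ref{lem:wall} give a compact domain $L_j\supset K_j$ and $h_j\in\Ocal^*(L_j)$, as close to $h_{j-1}$ on $L_{j-1}$ as we wish. The form $h_j\Phi$ has periods $\qgot$ on $L_j$, and the $|h_j\Phi|$-distance from $K_j$ to $bL_j$ is at least $1/2$.

If the approximations are close enough, the $h_j$ converge to some $h\in\Ocal^*(N)$ with $|h|\ge|h_j|/2$ on $L_j$ for all $j$. Then $h\Phi$ has periods $\qgot$. A path that diverges in $N$ crosses all but finitely many of the disjoint collars $L_j\setminus K_j$, each at a cost of at least $1/4$. Since $h\Phi$ is also complete at $P$, it is complete on $M$.

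If all ends are wild, then $P=\varnothing$. We may then take for $\Phi$ any lift with periods $\qgot$, and for $L_0$ any compact domain. This gives the density statement.
\end{proof}

\section{Applications of Theorem \ref{th:main} to minimal surfaces}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{th:general}]
Apply Theorem \ref{th:main} with $\qgot=0$. If $\G$ is full, then $\Lambda=\C^n$ and we may take $\qgot=i\mathfrak p$ for any flux $\mathfrak p$. For the approximation statement take $\qgot$ to be the periods of the given immersion's lift.

For injectivity we insert the general position argument of \cite[Section 5]{AFL} in the induction. Let $\G$ be full and $n\ge5$. Choose compact sets $L_j'\subset L_j\setminus P$ exhausting $M$. The immersion $X_j=2\int\Re(h_j\Phi)$, and all immersions close to it, separate the pairs of distinct points of $L_j'$ outside a compact set $Y\subset L_j'\times L_j'$ disjoint from the diagonal.

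For $(x,y)\in Y$, the proof of Lemma \ref{lem:spray} applies to the homology basis together with a path from $x$ to $y$. To keep the union Runge, choose the loops and discs away from $x$ and $y$, and join each of these two points to the loops by an arc. By compactness of $Y$, finitely many $b_k$ then make the periods and $\int_x^y$ of $e^{\sum\zeta_kb_k}h_j\Phi$ jointly submersive at $\zeta=0$, for all $(x,y)\in Y$.

Restrict $\zeta$ to the submanifold on which the periods equal $\qgot$, and let $X_\zeta$ be the corresponding immersions. The map $(\zeta,x,y)\mapsto X_\zeta(y)-X_\zeta(x)\in\R^n$ is a submersion near $\{0\}\times Y$. Since $n>4$, Sard's theorem shows that $X_\zeta$ is injective on $L_j'$ for almost every small $\zeta$. Replace $h_j$ accordingly before continuing. Injectivity of an immersion on a compact set persists under close approximation, so the limit is injective.
\end{proof}

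\begin{proof}[Proof of Theorem \ref{th:finite}]
Part (i) is Lemma \ref{lem:necessary}. In case (ii), every boundary end is wild by Lemma \ref{lem:boundary}, and every puncture is tame or wild by Lemma \ref{lem:puncture}(a). At least one end is therefore wild.

In case (iii), Lemma \ref{lem:puncture}(c) describes the complete lifts. By part (b) of that lemma, the quotient of two of them is meromorphic on the compactification of $M$, with divisor supported at the punctures. There are countably many such divisors, and each determines the quotient up to a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:simply}]
(a) If the puncture of $\C$ is not tame, apply Theorem \ref{th:finite}(ii). If it is tame, then \eqref{eq:repr} turns any global lift $f\,dz$ into the global lift $e^{-u-iu^*}f\,dz$ of slow growth. This lift is singular, because $\CP^1$ carries no nonzero holomorphic $1$-form. So it is complete, and there are no periods. The argument works for every $n\ge3$.

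(b) Write $g=b_0/a_0$ with holomorphic $a_0,b_0$ without common zeros. Then $f\,dz$ is a lift, where
\[
 f=\big(a_0^2-b_0^2,\ i(a_0^2+b_0^2),\ 2a_0b_0\big),\qquad |f|=\sqrt2\,(|a_0|^2+|b_0|^2).
\]
If $g=b/a$ with $a,b\in A^2$, then $(a,b)=k(a_0,b_0)$ for a holomorphic $k\not\equiv0$, and $k^2f$ is integrable. By Lemma \ref{lem:necessary} no lift is complete.

Conversely, suppose that $g$ is not the Gauss map of a complete immersion. By Theorem \ref{th:finite}, $hf$ is integrable on an annulus $\{r<|z|<1\}$ for some zero-free holomorphic $h$. Write $h=z^je^{k_++k_-}$, with $k_+$ holomorphic on $\D$ and $k_-$ bounded near $\T$. Then $e^{k_+/2}a_0$ and $e^{k_+/2}b_0$ belong to $A^2$, and their quotient gives $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Choose countably many properly embedded half-strips in $M$ such that every neighborhood of every end contains one of them. By Theorem \ref{th:general}, it suffices to show that for each such half-strip $U$ the maps integrable on $U$ form a meagre set.

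Fix a global coordinate on $U$ and a point $x_0\in U$. Let $Y_j$ be the set of maps having a representative $F$ on $U$ as in Definition \ref{def:wild}(a) with $|F(x_0)|=1$ and $\int_U|F|\,dA\le j$. The theorems of Montel, Hurwitz and Fatou show that $Y_j$ is closed.

Given a map $\G$ and a compact Runge set $K\ni x_0$, choose a linear form $\ell$ that does not vanish on the line $\G(x_0)$, and a small closed disc $\Delta\subset U\setminus K$. For the representatives $F$ of maps in $Y_j$ that are close to $\G$ on $K$, the number $|\ell(F(x_0))|$ is bounded below. By Jensen's formula, $\ell(F)$ has a bounded number of zeros in $\Delta$.

The quadric $Q_{n-2}$ is homogeneous, hence an Oka manifold, so Runge approximation holds for maps into it \cite[Chapter 5]{For}. We can thus approximate $\G$ on $K$ by global maps that meet $\{\ell=0\}$ at arbitrarily many points of $\Delta$. Hence $Y_j$ has empty interior.
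\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
Suppose that $g=b/a$ with $a,b\in A^2$. Up to a bounded term, $2T(r,g)$ is at most the mean of $\log(|a|^2+|b|^2)$ over $|z|=r$. Jensen's inequality then gives $\int_0^1e^{2T(r,g)}dr<\infty$.

Moreover $|b|\le C/(1-|z|)$, so $(\zeta-z)^2b$ is bounded on a horodisc at any $\zeta\in\T$. The zeros of $b$ in a Stolz angle at $\zeta$ therefore satisfy the Blaschke condition, as is well known \cite{SS}. Theorem \ref{th:simply}(b) now gives both assertions.
\end{proof}

\begin{example}\label{ex}
Let $M=\C_*$, and let $g$ be a nonconstant entire function for which the puncture $\infty$ is tame. The lifts that have slow growth at both ends and are singular at $0$ are
\[
 c\,z^{-j-1}\big(1-g^2,\ i(1+g^2),\ 2g\big)\,dz,\qquad c\in\C_*,\ j\ge0.
\]
Such a form has exact real part if and only if its residue at $0$ is real. If all Taylor coefficients of $g$ are positive, the second and third components of the residue cannot both be real.

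Thus $\sum z^j/(3j)!$, which has order $1/3$, is not the Gauss map of a complete minimal immersion of $\C_*$. The same holds for every entire function with positive coefficients and $\int^\infty T(r)r^{-3/2}dr<\infty$. On the other hand, $\cosh\sqrt z=\sum z^j/(2j)!$ has $T(r)\sim r^{1/2}/\pi$. By Theorem \ref{th:finite}(ii), it is the Gauss map of complete minimal immersions of $\C_*$ with every flux.
\end{example}

\end{document}
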